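\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{convention}{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}

\title{Stochastic targets and an $h$-principle for Ricci flow in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We represent Ricci flow on a closed manifold of any dimension as the reachable set of a driftless stochastic target problem with bounded controls.

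We then study a class of weak Ricci flows that give square-integrable controls. They are smooth outside a closed null set which Brownian motion almost surely avoids, and they satisfy the path space estimate by which Haslhofer and Naber define weak solutions. In dimension $n\ge3$, every Riemannian manifold is the initial slice of such a flow, defined for all time. Every closed Ricci flow continues in this way through its first singular time, unless it becomes singular everywhere.

On closed manifolds we determine the closure of the class. A smooth family of metrics $G_t$ is a limit of weak Ricci flows if and only if $D=\Ric+\frac12\partial_tG$ satisfies $0\le D\le\frac12(\tr D)G$. Thus these weak solutions always exist, and they obey an $h$-principle.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{NP}, Neel and Popescu represent Ricci flow on a closed surface as a stochastic target problem, following the treatment of mean curvature flow by Soner and Touzi \cite{ST03}. Their construction uses the fact that, on a surface, the flow is a scalar equation. One of their motivations is that a target problem asks for little regularity and may therefore lead to weak solutions, as it does for mean curvature flow \cite{ST02}. Here we address both the restriction on the dimension and the question of weak solutions. We first give a target problem in every dimension whose reachable set, for bounded controls, is the Ricci flow (Theorem~\ref{verification}). The rest of the paper concerns the existence and the structure of weak solutions.

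In dimension three there is a canonical flow through singularities, by the work of Kleiner and Lott \cite{KL} and Bamler and Kleiner \cite{BK}. For general dimensions, Haslhofer and Naber \cite{HN} characterized Ricci flow by a gradient estimate on path space and proposed this estimate as the definition of a weak solution. Choi and Haslhofer \cite{CH} verified it for the Kleiner--Lott flows and for Bamler's noncollapsed limits \cite{Bam}. To our knowledge, there has been no existence theorem for such solutions past the first singular time, for general initial metrics in dimension four or more.

We work with a concrete class of these solutions (Definition~\ref{weak}). They are smooth Ricci flows except on a closed null subset of each of a discrete set of time slices, and Brownian motion almost surely misses these subsets. For $n\ge3$ we prove that every Riemannian manifold, complete or not, starts such a flow on $[0,\infty)$ (Theorem~\ref{existence}). It follows that a closed Ricci flow can be continued through its first singular time, keeping almost every regular point (Corollary~\ref{continuation}).

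Our main result describes the closure of this class on a closed manifold (Theorem~\ref{hprinciple}). A smooth family $G_t$ is a limit of weak Ricci flows exactly when
\begin{equation}\label{cone}
0\le D\le\tfrac12(\tr_GD)\,G,\qquad\text{where } D=\Ric(G)+\tfrac12\partial_tG .
\end{equation}
The first inequality says that $G$ is a supersolution in the sense of McCann and Topping \cite{MT}. The second is an additional constraint, which arises because parallel transport preserves orientation. In particular, after rescaling, weak Ricci flows can follow any prescribed path of metrics (Corollary~\ref{anypath}). The approximating flows are uniformly bi-Lipschitz on bounded time intervals, and they are finite-energy distributional solutions of the Ricci--DeTurck equation.

Several earlier results are close to ours. The martingale property of gradients under Ricci flow is due to Arnaudon, Coulibaly and Thalmaier \cite{ACT}, and the use of a symmetric ``gamma'' as a control comes from \cite{CSTV}. Simon \cite{Si} and Koch and Lamm \cite{KoL} established well-posedness for metrics uniformly close to a smooth one. Our flows are bounded but leave that class. On surfaces, Giesen and Topping \cite{GT} flow arbitrary incomplete metrics, and Topping and Yin \cite{TY} flow measures, including measures with a part carried by a null set. In higher dimensions a smooth complete flow need not exist \cite{nonex}. Nonuniqueness after genuine singularities is studied in \cite{AK,Ad}.

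Our method is a form of convex integration. We borrow from Nash \cite{Nash} the splitting of a metric defect into elementary pieces, and from M\"uller and \v Sver\'ak \cite{MS} the use of iterated laminates. The passage from flexibility to existence parallels that for the Euler equations \cite{DS,Wi}, and \eqref{cone} plays the role that Burnett's conjecture \cite{Bu} assigns to massless matter in general relativity. The growth of length that drives the construction is familiar from flows with torus symmetry \cite{Ham,LS}. The new ingredient is a control argument which keeps an infinite cascade of oscillations bounded while steering it to a prescribed smooth metric.

The paper is organized as follows. Section~\ref{s:target} sets up the target problem and Section~\ref{s:ver} proves the verification theorem. Section~\ref{s:weak} introduces weak Ricci flows and proves the path space estimate for them, and Section~\ref{s:apriori} collects the parabolic estimates we need.

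Section~\ref{s:osc} computes the effect of a single oscillation and solves the resulting control problem. Section~\ref{s:cascade} is the heart of the paper. It shows that a weak flow can enlarge a metric by a prescribed amount in an arbitrarily short time. Existence follows in Section~\ref{s:exist}, and the $h$-principle is proved in Section~\ref{s:h}.

We end with what is not proved. Our solutions are not canonical. We make no claim that their singular sets have parabolic codimension four, and their scalar curvature has no lower bound in terms of the initial metric, since the volume can grow arbitrarily fast. The existence, for $n\ge4$, of flows through singularities with the partial regularity of \cite{Bam} is not settled here. Our results show that the path space estimate, even together with uniform noncollapsing, cannot single out such flows.

\section{Stochastic target formulation}\label{s:target}

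\subsection{Ricci flow and Brownian motion}
Throughout, $M$ is a connected $n$-manifold without boundary. Let $g_t$ solve $\partial_tg=-2\Ric(g)$. Brownian motion $X_\tau$ started at $(x,t)$ runs backward in time, with generator $\Delta_{g_{t-\tau}}$. It has a horizontal lift $U_\tau$, a $g_{t-\tau}$-orthonormal frame at $X_\tau$, driven by a standard Brownian motion $W$ in $\R^n$. If $u$ solves the heat equation along the flow and $Du$ is its spatial differential, then \cite{ACT,HN}
\begin{equation}\label{mart}
d\bigl[u(X_\tau)\bigr]=\sqrt2\sum_jDu(U_\tau e_j)\,dW^j,\qquad
d\bigl[Du(U_\tau e_i)\bigr]=\sqrt2\sum_j\Hess u(U_\tau e_i,U_\tau e_j)\,dW^j,
\end{equation}
with $u$ evaluated at time $t-\tau$.

We also use DeTurck's gauge. A \emph{reference} is a smooth family $h_t$ of complete metrics with injectivity radius bounded below, such that the curvature, $\partial_th$ and all their derivatives are bounded on compact time intervals. Let $\nabla$ be the connection of $h_t$. The Ricci--DeTurck equation is $\partial_tg=-2\Ric(g)+\mathcal L_\xi g$, where $\xi^k=g^{ab}(\Gamma(g)-\Gamma(h))^k_{ab}$. By \cite{Shi} it has the form
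\begin{equation}\label{rdt}
\partial_tg=g^{ab}\nabla_a\nabla_bg+Q_g(\nabla g,\nabla g)+P(g).
\end{equation}
Here $Q_g$ is a quadratic form built tensorially from $g$ alone, and $P$ contains no derivatives of $g$. A solution is a Ricci flow with respect to the time direction $\partial_t-\xi$, and its heat operator is
\[
\square=\partial_t-g^{ab}\nabla_a\nabla_b .
\]

\begin{convention}
Norms are taken with respect to $h$ unless marked otherwise, and $\|\cdot\|$ is the supremum over $M$. A metric is \emph{tame} if it is uniformly equivalent to $h$ and all its covariant derivatives are bounded. A tame metric starts a unique tame solution of \eqref{rdt} for a short time \cite{Shi,Si}. On a closed manifold every smooth metric is tame.
\end{convention}

\subsection{The target problem}
Let $M$ be closed and fix a smooth embedding $\iota\colon M\to\R^\ell$. A state is a pair $Y=(y,\sigma)\in\R^\ell\times\R^{\ell\times n}$. A control is a progressively measurable process $\Gamma$ with values in the \emph{symmetric} bilinear maps $\R^n\times\R^n\to\R^\ell$. The state evolves by
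\begin{equation}\label{control}
dy=\sqrt2\sum_j\sigma e_j\,dW^j,\qquad d(\sigma e_i)=\sqrt2\sum_j\Gamma(e_i,e_j)\,dW^j .
\end{equation}
The target is the orthonormal frame bundle of the initial metric,
\[
\cS_0=\{(\iota(x),D\iota\circ U):U\text{ is a $g_0$-orthonormal frame at }x\}.
\]

\begin{definition}
The reachable set $V(t)$ consists of the initial states for which some bounded control gives $Y_t\in\cS_0$ almost surely.
\end{definition}

The dynamics \eqref{control} have no drift and do not involve curvature. The metric enters only through the target.

\section{Verification for bounded controls}\label{s:ver}

Let $g_t$, $t\in[0,T)$, be the Ricci flow from $g_0$ on the closed manifold $M$. Let $\Phi_t\colon M\to\R^\ell$ solve the heat equation along it with $\Phi_0=\iota$, and put
\[
\cS_t=\{(\Phi_t(x),D\Phi_t\circ U):U\text{ is a $g_t$-orthonormal frame at }x\}.
\]
If $\Phi_t$ is an embedding, then $\cS_t$ determines $(M,g_t)$, since $\sigma\sigma^{\mathsf T}$ is the push-forward of $g_t^{-1}$.

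\begin{theorem}\label{verification}
Let $t<T$. If $\Phi_s$ is an embedding for all $s\le t$, then $V(s)=\cS_s$ for all $s\le t$. This hypothesis can always be arranged by adding finitely many components to $\iota$.
\end{theorem}

\begin{proof}
By \eqref{mart}, the process $(\Phi(X_\tau),D\Phi\circ U_\tau)$ solves \eqref{control} with the bounded feedback control $\Gamma^*=\Hess\Phi(U\cdot,U\cdot)$. It stays on $\cS_{t-\tau}$, so $\cS_t\subset V(t)$.

For the converse, let $\pi_s$ be the nearest point projection onto the compact submanifold $\cS_s$, defined in a tube of fixed radius. Put $\psi(Y,s)=Y-\pi_s(Y)$, and extend $\Gamma^*$ to the tube using $\pi_s$. With $b_j=(\sigma e_j,\Gamma(\cdot,e_j))$, It\^o's formula gives
\[
d\psi=\sqrt2\sum_jZ_j\,dW^j+A\,d\tau,\qquad Z_j=D\psi(b_j),\quad A=-\partial_s\psi+\sum_jD^2\psi(b_j,b_j).
\]
By the first paragraph, $Z$ and $A$ vanish when $Y\in\cS_s$ and $\Gamma=\Gamma^*$.

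For $Y\in\cS_s$, the affine map $\Gamma\mapsto Z$ is injective. Indeed, a vector $(0,\dot\sigma)$ is tangent to $\cS_s$ only if $\dot\sigma=\sigma B$ with $B$ skew. So $Z=0$ forces $(\Gamma-\Gamma^*)(e_i,e_j)=\sum_kB_{kij}\sigma e_k$, with $B_{kij}$ skew in $k,i$ and symmetric in $i,j$. Such a tensor is zero. Hence, for a given bound on the control, throughout the tube
\[
|Z|\ge c|\Gamma-\Gamma^*|-C|\psi|,\qquad|A|\le C|\Gamma-\Gamma^*|+C|\psi| .
\]
The drift of $|\psi|^2$ is $2|Z|^2+2\langle\psi,A\rangle$, which is therefore at least $-C|\psi|^2$.

As in \cite{NP}, we now truncate. Let $\rho$ be a smooth nondecreasing function of $|\psi|^2$ that equals $|\psi|^2$ near $\cS_s$ and is constant outside a smaller tube. Its drift is at least $-C\rho$ everywhere, so $\rho(Y_0,t)\le e^{Ct}\E\rho(Y_t,0)$. The right side vanishes for a successful control, whence $Y_0\in\cS_t$. The same argument applies to each $s\le t$.

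Finally, the heat evolution from time $0$ to time $s$ has dense range in $C^\infty(M)$, by duality and backward uniqueness for the conjugate heat equation \cite{LM}. So finitely many heat solutions embed $M$ at time $s$, and hence at nearby times. Compactness of $[0,t]$ finishes the proof.
\end{proof}

\section{Weak Ricci flows}\label{s:weak}

We now allow the metric to be discontinuous on a set that Brownian motion does not see. The manifold need not be compact.

\begin{definition}\label{weak}
Let $\gamma$ be a smooth metric on $M$. A \emph{piece} with initial metric $\gamma$ is a smooth solution $g$ of \eqref{rdt} on $M\times(t_0,t_1]$, uniformly tame on compact subintervals, such that:
\begin{enumerate}
\item[(W1)] $g\ge c\gamma$ for some $c>0$, and $g$ is bounded near each point of $M\times\{t_0\}$.
\item[(W2)] There is a closed set $S\subset M$ of zero volume such that $g$ extends smoothly to $(M\setminus S)\times[t_0,t_1]$, with value $\gamma$ at time $t_0$.
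\item[(W3)] Brownian motion started anywhere and run back to time $t_0$ converges almost surely to a point of $M\setminus S$.
\end{enumerate}
A \emph{weak Ricci flow} is a locally finite succession of pieces, each starting from the final metric of the one before. Different pieces may use different references. If they all use $h$, we say that the flow is \emph{relative to $h$}.
\end{definition}

Every time slice of a weak flow is a smooth metric. After removing the sets $S\times\{t_0\}$ and undoing the gauge, we have a smooth Ricci flow spacetime in the sense of \cite{KL}, which we call the \emph{regular part}. By (W3), Brownian motion and its horizontal lift stay in the regular part until they reach the initial slice. We write $P_{t,s}f(x)=\E f(X_{t-s})$.

\begin{proposition}\label{path}
Let $g$ be a weak Ricci flow, and let $f$ be a bounded smooth function with $|Df|_{g_s}$ bounded. Then $u_t=P_{t,s}f$ is smooth on each slice and solves the heat equation on the regular part. The processes in \eqref{mart} are bounded martingales, and
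\begin{equation}\label{grad}
|Du_t|_{g_t}\le\frac{\|f\|}{\sqrt{2(t-s)}} .
\end{equation}
Moreover, if $F=f(X_{\tau_1},\dots,X_{\tau_m})$ with $f\in C_c^\infty(M^m)$, then
\begin{equation}\label{HN}
D(\E F)(U_0e)=\E\sum_iD_if(U_{\tau_i}e)\qquad(e\in\R^n).
\end{equation}
\end{proposition}

Taking norms in \eqref{HN} gives $|\nabla\E F|\le\E|\nabla^\parallel F|$, where $\nabla^\parallel$ is the parallel gradient on path space. This is the inequality that defines weak solutions in \cite{HN,CH}.

\begin{proof}
Suppose that $s=t_0$ is the initial time of a piece. Let $u^\eps$ be the bounded heat solution equal to $f$ at time $t_0+\eps$. By (W1) and Bochner's formula on the tame part of the flow, $|Du^\eps|_g\le C$ uniformly in $\eps$. By (W3), $u^\eps\to u$ pointwise. So $u$ is a smooth solution for $t>t_0$, with $|Du|_g\le C$.

By (W1), the coefficients of $\square$ are locally bounded, so $u$ is continuous up to $t_0$ with value $f$. By (W2) and boundary regularity, it is smooth up to $t_0$ outside $S$. At time $t_1$, $u$ satisfies the hypotheses on $f$, and we can pass to the next piece.

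Now \eqref{mart} holds along the whole path, and both local martingales are bounded. In particular $|Du|_g^2$ is a submartingale. Together with $2\E\int|Du|_g^2\,d\tau\le\|f\|^2$, this gives \eqref{grad}.

For $m=1$, \eqref{HN} is the martingale property. For products $f_1(X_{\tau_1})\cdots f_m(X_{\tau_m})$ it follows by induction from the Markov property and the Leibniz rule. The general case follows by $C^1$ approximation.
\end{proof}

If $M$ is closed, we may apply the proposition to the components of $\iota$. Thus every weak Ricci flow gives a solution of \eqref{control} that hits $\cS_0$ almost surely, with $\E\int|\Gamma|^2d\tau<\infty$. For closed $M$ and any smooth $w$ on $M\times[s,t]$, It\^o's formula also gives
\begin{equation}\label{duhamel}
w_t-P_{t,s}w_s=\int_s^tP_{t,r}(\square w)_r\,dr .
\end{equation}

\section{A priori bounds for nearby solutions}\label{s:apriori}

The following estimates are standard (compare \cite{Si}). We include the proof because the dependence of the constants matters.

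\begin{lemma}\label{stability}
Let $\hat g$ be a uniformly tame smooth family on $[t_0,t_1]$ with $\Lambda^{-1}h\le\hat g\le\Lambda h$ and $1+|\nabla\hat g|^2+|\nabla^2\hat g|\le K$. There are $\eps_*,C>0$, depending only on $\Lambda$ and $h$, with the following properties.
\begin{enumerate}
\item[(a)] Suppose that $\hat g$ solves \eqref{rdt} up to an error of norm at most $E$, that $g_{t_0}$ is tame, and that
\[
e^{CK(t_1-t_0)}\bigl(\|g_{t_0}-\hat g_{t_0}\|+E(t_1-t_0)\bigr)<\eps_* .
\]
Then the solution $g$ from $g_{t_0}$ exists on $[t_0,t_1]$, and $\|g-\hat g\|$ is at most the left side.
\item[(b)] Suppose that $g$ solves \eqref{rdt} on $B\times[t_0,t_1]$, where $B$ is a ball, and that $|g-\hat g|\le\eps_*$. Then all derivatives of $g$ are bounded on $B'\times[t',t_1]$, for $B'\Subset B$ and $t'>t_0$, by constants independent of $g$. If $g=\hat g$ at time $t_0$, we may take $t'=t_0$. Here $\hat g$ need only be given on $B$.
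\item[(c)] If $M$ is closed, $g$ and $\hat g$ both solve \eqref{rdt}, and $|g-\hat g|\le\eps_*$, then
\[
\iint|\nabla(g-\hat g)|^2\le C\int|g_{t_0}-\hat g_{t_0}|^2+CK\iint|g-\hat g|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=g-\hat g$. While $|w|\le\eps_*$, subtracting the equations gives $|\square w|\le C(|\nabla w|^2+K|w|)+E$. For small $\eps_*$ it follows that
\begin{equation}\label{wsq}
\square|w|^2\le-c|\nabla w|^2+CK|w|^2+2E|w| .
\end{equation}
The maximum principle gives the bound in (a), and (b) allows the solution to be continued.

For (b), differentiating the equation gives $\square|\nabla w|^2\le-c|\nabla^2w|^2+C|\nabla w|^4+C_1$, where only $C_1$ depends on the derivatives of $\hat g$. Let $\psi=(A\eps_*^2+|w|^2)|\nabla w|^2$. The cross term in $\square\psi$ is at most $C\eps_*|\nabla w|^2|\nabla^2w|$. Choosing $A$ large and then $\eps_*$ small, we obtain $\square\psi\le-c\psi^2+C_1$. A cutoff function now bounds $\nabla w$ locally, up to $t_0$ if $w$ vanishes there. Linear parabolic estimates bound the higher derivatives.

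For (c), integrate \eqref{wsq} with $E=0$. Integration by parts produces a term bounded by $C\int(|\nabla w|+\sqrt K)|w||\nabla w|$, which is absorbed.
\end{proof}

\section{Controlling an oscillation}\label{s:osc}

\subsection{Basic idea}
A rapidly oscillating metric relaxes under the flow to a slowly varying one. Read backward in time, this replaces one value of the metric by a range of values. Their mean is shifted by an amount quadratic in the amplitude. So the logarithm of the metric behaves like a controlled diffusion, with the direction and the amplitude of the oscillation as controls, and with one step for each length scale. We want to keep this process bounded and bring it exactly to zero. For $n\ge3$ the shift points the right way to make this possible.

\subsection{One oscillation}
Consider the metric $\sum_je^{2z_j}dy_j^2$ on $\R^n$, where $z=(z_1,\dots,z_n)$ depends only on $y=y_i$ and $t$, and take the Euclidean reference. Let primes denote $\partial_y$, dots denote $e^{-z_i}\partial_y$, and let sums over $l$ omit $i$. Then $\xi=e^{-2z_i}(z_i'-\sum_lz_l')\partial_y$. The Ricci tensor is diagonal, with eigenvalue $-\sum_l(\ddot z_l+\dot z_l^2)$ in direction $i$, and $-\ddot z_j-\dot z_j\sum_l\dot z_l$ in direction $j\ne i$. Substituting, we find that \eqref{rdt} becomes
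\begin{equation}\label{oned}
\partial_tz=e^{-2z_i}\Bigl(z''+\bigl(|z'|^2-2(z_i')^2\bigr)e_i\Bigr).
\end{equation}
Fix a smooth $2\pi$-periodic function $\varphi\ge-1$ with mean zero and with $\varphi=-1$ on $[-1,1]$. Let $v>0$ be the mean of $\varphi^2$.

\begin{lemma}\label{shift}
For $b\in\R^n$ and small $k\in\R^n$, the solution of \eqref{oned} with initial value $b+k\varphi$ exists for all time and is smooth in $(b,k,y,t)$. It satisfies
\[
|z-b-H_i(k)|\le C|k|\exp\bigl(-\tfrac12e^{-2b_i}t\bigr),
\]
where $H_i$ is smooth and
\begin{equation}\label{H}
H_i(k)=v\Bigl(k_ik+\tfrac12\bigl(|k|^2-2k_i^2\bigr)e_i\Bigr)+O(|k|^3).
\end{equation}
\end{lemma}

\begin{proof}
Adding a constant to $z$ only rescales time, so we may take $b=0$. We seek $z=H+w$, with $H$ constant and $e^{t/2}w$ in the parabolic H\"older space $C^{2,\alpha}$ of $S^1\times[0,\infty)$. The equation and the initial condition define a smooth map of $(H,w)$. Its derivative at zero is $(H,w)\mapsto(\partial_tw-w'',H+w|_{t=0})$. This is an isomorphism onto the corresponding weighted $C^\alpha$ space times $C^{2,\alpha}(S^1)$, because nonconstant Fourier modes decay at rate at least $1$. The inverse function theorem and parabolic regularity give everything except \eqref{H}.

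Writing $\langle\cdot\rangle$ for the mean over $y$ and integrating by parts, we have
\[
H_i(k)=\int_0^\infty\Bigl\langle e^{-2z_i}\bigl(2z_i'z'+(|z'|^2-2(z_i')^2)e_i\bigr)\Bigr\rangle\,dt .
\]
Here $z'=k\,(e^{t\partial_y^2}\varphi)'+O(|k|^2e^{-t/2})$. Since $\int_0^\infty\langle((e^{t\partial_y^2}\varphi)')^2\rangle\,dt=v/2$, formula \eqref{H} follows.
\end{proof}

\subsection{Steering to zero}
Call a vector $\omega\in\R^n$ \emph{spread} if $\omega_i>0$ and $2\omega_i^2<|\omega|^2$ for all $i$. Spread vectors exist exactly when $n\ge3$, and then $(1,\dots,1)$ is one of them.

Fix a spread unit vector $\omega$. For a small angle $\alpha$ and a large number $R$, let $\mathbb B$ be the closed ball of center $R\omega$ and radius $\rho=R\sin\alpha$. Put
\[
\cC=\bigcup_{s\ge0}s\mathbb B=\{a:\langle a,\omega\rangle\ge|a|\cos\alpha\},\qquad N(a)=\min\{s\ge0:a\in s\mathbb B\}.
\]
The sublevel sets of $N$ are convex, and $|a|/(2R)\le N(a)\le|a|/(R\cos\alpha)$. We take $\alpha$ so small that $\cos\alpha\ge3/4$ and all nonzero vectors of $\cC$ are spread. By compactness and the positivity of $\omega$, we may also assume that
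\begin{equation}\label{component}
|\nu|=1,\quad\langle\nu,\omega\rangle\ge-\sin\alpha\quad\Longrightarrow\quad\max_i\nu_i\ge c_1>0 .
\end{equation}

\begin{lemma}\label{steer}
For $R$ large and then for every sufficiently small $\eps>0$, the following holds. To each $a\in\cC$ we can assign an index $i$ and a smooth path $(b(s),k(s))$, $s\in[0,1]$, with $k(0)=0$ and $|k|\le2\eps$, such that:
\begin{enumerate}
\item $b(s)+H_i(k(s))=a$ for all $s$.
\item All values of $b(s)+k(s)\varphi$ lie in $\cC$ and satisfy $N\le\max(1,N(a))$.
\item The point $\Theta(a)=b(1)-k(1)$ satisfies $N(\Theta(a))\le N(a)-c\eps^2$ if $|a|\ge R/2$. It satisfies $|\Theta(a)|\le|a|-\eps/2$ if $\eps<|a|<R/2$, and $\Theta(a)=0$ if $|a|\le\eps$.
\end{enumerate}
The derivatives of these paths are bounded uniformly for bounded $a$, and the path for $a=0$ is zero.
\end{lemma}

By (3), every bounded subset of $\cC$ is mapped to $0$ by some iterate of $\Theta$.

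\begin{proof}
\emph{Case $|a|\ge R/2$.} Here we oscillate tangentially to a sphere. Write $N=N(a)\ge1/4$ and $a=NR\omega+N\rho\nu$ with $|\nu|=1$. Since $N$ is the smaller root of $|a-sR\omega|^2=s^2\rho^2$, we have $\langle\nu,\omega\rangle\ge-\sin\alpha$. Choose $i$ with $\nu_i\ge c_1$. As $n\ge3$, there is a unit vector $\kappa$ orthogonal to both $\nu$ and $e_i$. Let $k=s\eps\kappa$ and $b=a-H_i(k)$. By \eqref{H}, $H_i(k)=\frac v2|k|^2e_i+O(|k|^3)$, so
\[
|b+k\varphi-NR\omega|^2\le N^2\rho^2-N\rho|k|^2(vc_1-C|k|)+C|k|^2 .
\]
For $R$ large and $\eps$ small, $b+k\varphi$ is therefore within $N\rho-\frac14vc_1|k|^2$ of $NR\omega$. It follows that it lies in $\cC$ and that $N(b+k\varphi)\le N-vc_1|k|^2/(8R)$. This proves (2) and (3).

\emph{Case $0<|a|<R/2$.} Here we oscillate along a ray. Put $\mu=\min(1,\eps/|a|)$ and $\lambda=s\mu$. For an index $i$ to be chosen, the contraction principle gives a solution $b$ of $b+H_i(\lambda b)=a$. It is smooth in $(a,\lambda)$, and
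\[
|b-a|\le C\lambda^2|a|^2\le C\eps|a| .
\]
Let $k=\lambda b$. Then $b+k\varphi=(1+\lambda\varphi)b$ is a nonnegative multiple of $b$, of length at most $|a|+C\eps$. So (2) follows once we show that $b\in\cC$.

By \eqref{H},
\[
(1+v\lambda^2b_i)\,b=a-\beta e_i+O(\eps\beta),\qquad\beta=\tfrac v2\lambda^2\bigl(|b|^2-2b_i^2\bigr).
\]
We have used that $\beta$ is comparable to $\lambda^2|a|^2$, because the unit vectors of $\cC$ form a compact set of spread vectors. In particular $0\le\beta\le C\eps|a|$.

The cone is $\{F\le0\}$, where $F(a)=|a|\cos\alpha-\langle a,\omega\rangle$. On its boundary, the gradient of $F$ is $(\sin\alpha)\nu$ for a unit vector $\nu$ with $\langle\nu,\omega\rangle=-\sin\alpha$. By \eqref{component}, there is $c>0$ such that, for each nonzero $a\in\cC$, either $F(a)\le-c|a|$ or $\partial_iF(a)\ge c$ for some $i$. In the first case any index will do. In the second we choose that index and get
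\[
F\bigl(a-\beta e_i+O(\eps\beta)\bigr)\le F(a)-c\beta+C\eps\beta+C\beta^2/|a|\le0 .
\]
Thus $b\in\cC$.

Finally, $\Theta(a)=(1-\mu)b(1)$. This vanishes if $|a|\le\eps$, and otherwise it has length at most $|a|-\eps+C\eps^2$.
\end{proof}

\section{Instantaneous expansion}\label{s:cascade}

We now perform these oscillations on a manifold, at infinitely many scales.

\begin{theorem}\label{expand}
Let $n\ge3$, let $h$ be a reference on $[0,T]$, and let $\gamma$ be any smooth metric on $M$. Let $\gamma'$ be a tame metric of one of the following two forms.
\begin{enumerate}
\item[(I)] $\gamma'=\sum_ie^{2\chi\omega_i}\theta^i\otimes\theta^i$ on an open set $\Omega$ with a $\gamma$-orthonormal coframe $\theta$, and $\gamma'=\gamma$ elsewhere. Here $\omega$ is spread and $0\le\chi\in C_c^\infty(\Omega)$.
\item[(II)] $\gamma'=e^{2\chi}\gamma$, with $0\le\chi\in C^\infty(M)$.
\end{enumerate}
Suppose that the tame solution $g'$ of \eqref{rdt} from $\gamma'$ exists on $[0,T]$. Then for every $\eta>0$ there are a piece $g$ on $[0,T]$ with initial metric $\gamma$, and a time $\vartheta\in(0,\eta]$, such that
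\[
\|g-g'\|\le\eta\ \text{ on }[\vartheta,T],\qquad\int_0^\vartheta\bigl(\|g\|+\|g^{-1}\|\bigr)\,dt\le\eta .
\]
If $M$ is closed, then also $\nabla g\in L^2(M\times(0,T))$.
\end{theorem}

\begin{proof}
We normalize $|\omega|=1$, take $\omega$ proportional to $(1,\dots,1)$ in case (II), and use the notation of Lemma~\ref{steer}. Balls and distances are those of $\gamma$.

For a field $x$ of $\gamma$-symmetric endomorphisms, put $\gamma[x]=\gamma(e^{2x}\cdot,\cdot)$. In case (I), call $x$ \emph{admissible} if it has compact support in $\Omega$ and is diagonal in the given frame, with diagonal in $\cC$. In case (II), call it admissible if its vector of eigenvalues lies in $\cC$. In that case $\cC$ and $N$ depend only on the trace and the Hilbert--Schmidt norm of $x$. In both cases, the admissible values at a point with $N$ at most a given number form a convex set. Also $\gamma[x]\ge\gamma$, and $\gamma'=\gamma[x_0]$ with $x_0$ admissible.

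We construct admissible fields $x_j$, with $\gamma[x_j]$ tame, whose flows $g^j$ exist on $[0,T]$. We start from $g^0=g'$. Fix an exhaustion of $M$ by compact sets $K_j$, with $K_j=M$ if $M$ is closed. The numbers $\eta_j$, $r_j$, $\delta_j$, $\vartheta_j$ below can each be taken as small as we wish in terms of all earlier choices. We always require $\delta_j\le r_j/100$ and $r_{j+1}\le\delta_j/100$.

\medskip
\emph{Step 1. One stage of the construction.} Suppose that $x_j$ is given. Take $r$ small, and let $\mathcal P_j$ be a maximal $2r$-separated subset of $K_j$. We change $x_j$ only in those balls $B(p,r)$, $p\in\mathcal P_j$, on which it is not identically zero.

In such a ball, take an orthonormal coframe $\theta$ in which $x_j(p)=\diag a$. In case (I) we use the given one, and in case (II) we transport an eigenbasis radially from $p$. Let $i$, $b(s)$, $k(s)$ be assigned to $a$ by Lemma~\ref{steer}, and let $z(s;y,t)$ solve \eqref{oned} with initial value $b(s)+k(s)\varphi$. Thus $z(0;\cdot,\cdot)=a$. For every $s$, $z$ stays within $C\eps$ of $a$ and converges to $a$ exponentially.

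Let $y_p$ be the normal coordinate at $p$ whose differential at $p$ is $\theta^i$. Choose a cutoff $\zeta_p$ supported in $B(p,r)$ and equal to $1$ on $B(p,r/2)$, and a cutoff $s_p$ supported in $B(p,r/2)$ and equal to $1$ on $B(p,r/4)$. Both take values in $[0,1]$. In the ball, set
\[
\hat x(\cdot,t)=(1-\zeta_p)\,x_j+\zeta_p\diag z\bigl(s_p;\,y_p/\delta,\,t/\delta^2\bigr).
\]
Elsewhere set $\hat x=x_j$. Define $x_{j+1}=\hat x(\cdot,0)$. By convexity and Lemma~\ref{steer}(2), $x_{j+1}$ is admissible and
\begin{equation}\label{Nbound}
N(x_{j+1}(q))\le\max\Bigl(1,\sup_{B(q,2r)}N(x_j)\Bigr).
\end{equation}

Let $\hat g=\gamma[\hat x]$ and fix $L>0$. For $t\le L\delta^2$ and $\delta$ small in terms of $L$ and $r$, we have $1+|\nabla\hat g|^2+|\nabla^2\hat g|\le C_L\delta^{-2}$, with $C_L$ independent of $r$ and $\delta$. Moreover, $\hat g$ solves \eqref{rdt} up to an error
\[
E\le C_L\,r\,\delta^{-2}+C_{L,r}\,\delta^{-1}.
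\]
To see this, note that the terms of order $\delta^{-2}$ are those in which every derivative falls on $y_p/\delta$ or $t/\delta^2$. They occur only where $\zeta_p=1$. If $dy_p$ were equal to $\theta^i$, they would cancel, by \eqref{oned} and the tensorial nature of $Q_g$. But $|dy_p-\theta^i|\le Cr$.

Lemma~\ref{stability}(a) now shows that $g^{j+1}$ exists on $[0,L\delta^2]$, where
\[
\|g^{j+1}-\hat g\|\le C_L'r+C_{L,r}'\delta .
\]
At time $L\delta^2$, Lemma~\ref{shift} gives $\|\hat g-\gamma[x_j]\|\le Ce^{-cL}+Cr$, with constants depending on $j$ but not on $L$, $r$ or $\delta$.

Choose $L$ large, then $r=r_j$ small, and then $\delta=\delta_j$ small. Put $\vartheta_j=L\delta_j^2$. At this time $g^{j+1}$ is as close as we wish to $\gamma[x_j]$, and hence to $g^j$. We apply Lemma~\ref{stability}(a) once more, now with $\hat g=g^j$. It follows that $g^{j+1}$ exists on $[0,T]$, and that we can arrange the following.
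\begin{enumerate}
\item[(A)] We have $e^{-\eta_j}g^j\le g^{j+1}\le e^{\eta_j}g^j$ on $M\times[\vartheta_j,T]$. Outside the modified balls, this holds for all $t\in[0,T]$.
\item[(B)] For $t\le\vartheta_j$, both $g^j$ and $g^{j+1}$ lie between $e^{-C\eps}\gamma[x_j]$ and $e^{C\eps}\gamma[x_j]$, with $C=C(n)$.
\end{enumerate}

\medskip
\emph{Step 2. The limit.} We take $\sum\eta_j$ small and $\vartheta_j\downarrow0$. By (A) and Lemma~\ref{stability}(b), the $g^j$ converge smoothly for $t>0$ to a solution $g$, which is uniformly tame on compact subintervals of $(0,T]$. It is within $\eta$ of $g'$ on $[\vartheta_0,T]$.

If the $r_j$ decrease fast enough, \eqref{Nbound} shows that the $x_j$ are locally bounded, uniformly in $j$. In case (I) their supports also stay in a compact subset of $\Omega$. By (A) and (B), for $t\in[\vartheta_{j+1},\vartheta_j]$ the metric $g_t$ is within a fixed factor of $\gamma[x_j]$. This gives (W1).

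Since $\vartheta_j$ is chosen after $x_j$, we can also arrange the integral bound in the theorem, with $\vartheta=\vartheta_0$. The Brownian motion of $g$ has generator $g^{ab}\nabla_a\nabla_b$. Since $\int\|g^{-1}\|\,dt<\infty$ and $h$ has bounded geometry, it converges almost surely as the time decreases to $0$.

For $p\in\mathcal P_j$, let $\mathcal Q_p$ be a maximal $\delta_j$-separated set of points of $B(p,r_j/5)$ at which $y_p\in2\pi\delta_j\mathbb Z$. (In an unmodified ball, take $y_p$ to be any normal coordinate.) Every point of $B(p,r_j/8)$ is within $10\delta_j$ of $\mathcal Q_p$. Because $\varphi=-1$ on $[-1,1]$,
\begin{equation}\label{plateau}
x_{j+1}=\diag\Theta(a)\quad\text{on }B(q,\delta_j/2),\quad q\in\mathcal Q_p,
\end{equation}
where $x_j(p)=\diag a$. If $\Theta(a)=0$, we call $B(q,\delta_j/4)$ a \emph{hole}. Let $S$ be the complement of the union of all holes.

At stage $l$, the set where $x_l$ vanishes recedes by at most $2r_l$. Since $\sum_{l>j}2r_l\le\delta_j/40$, no ball modified after stage $j$ meets a hole made at stage $j$. So on a hole, all later $g^l$ start from $\gamma$, and by (A) they converge uniformly up to time $0$. Lemma~\ref{stability}(b), with $\hat g=\gamma$ on a short time interval, shows that $g$ is smooth up to time $0$ outside $S$, with value $\gamma$.

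\medskip
\emph{Step 3. Brownian motion ends in a hole.} Let $Y$ be any diffusion, run backward and converging at time $0$, whose coefficients are locally bounded and locally uniformly elliptic. Fix a compact set $K$. The support theorem \cite[Theorem I.8.5]{Bass}, after scaling, gives $c>0$ with the following property for all small $\varrho$. If $Y$ is within $10\varrho$ of a point $q$ near $K$ at time $\varrho^2$, then at any prescribed time in $[0,\varrho^2/2]$ it lies in $B(q,\varrho/8)$ with conditional probability at least $c$.

The values of all the $x_j$ near $K$ lie in a bounded set. By Lemma~\ref{steer}(3), some fixed number $m$ of applications of $\Theta$ sends them to zero. In case (II), reordering the eigenvalues between steps does not affect this.

Suppose that $j$ is large and that $Y$ is in $K$ at time $r_j^2$. It is then within $2r_j$ of some $p\in\mathcal P_j$. With probability at least $c$ it is in $B(p,r_j/8)$ at time $\delta_j^2$, and so within $10\delta_j$ of some $q\in\mathcal Q_p$. With further probability at least $c$ it is in $B(q,\delta_j/4)$ at time $r_{j+1}^2$. The nearest point of $\mathcal P_{j+1}$ then lies in $B(q,\delta_j/2)$, where \eqref{plateau} holds.

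We repeat this for $m$ stages, running the last move to time $0$. The final ball is a hole. Hence, given the path down to time $r_j^2$, the endpoint of $Y$ is outside $S$ with probability at least $c^{2m}$.

By L\'evy's zero--one law, these conditional probabilities converge almost surely to the indicator of the event that the endpoint is outside $S$. Since $Y$ converges, it eventually stays in one of the compact sets $K_l$. So this indicator is almost surely positive, and thus equal to $1$.

Applied to the Brownian motion of $g$, this proves (W3). Applied to the Brownian motion of $h_0$, whose law has a positive density, it shows that $S$ has zero volume. This completes (W2).

\medskip
\emph{Step 4. Finite energy.} Let $M$ be closed. All the $g^j$ then satisfy two-sided bounds with a constant $\Lambda$ independent of $j$ and of small $\eps$. We choose $\eps$ and the $\eta_j$ so small that (A) and (B) give $|g^{j+1}-g^j|\le\eps_*$.

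Let $S_j$ be the complement of the holes made before stage $j$. The disjoint balls $B(q,\delta_j/2)$, $q\in\mathcal Q_p$, fill a fixed fraction of $B(p,r_j)$. The disjoint balls $B(p',r_{j+1})$ contained in them fill a fixed fraction of each. Iterating, the holes made in stages $j,\dots,j+m-1$ fill a fixed fraction of every $B(p,r_j)$.

Choose $r_j$ so that the $4r_j$-neighborhood of $S_j$ has volume at most $|S_j|+2^{-j}$. Covering $S_j$ by the balls $B(p,2r_j)$ that meet it, we get $|S_{j+m}|\le(1-c)(|S_j|+2^{-j})$. So $|S_j|$ decays geometrically.

At time $0$, $g^{j+1}-g^j$ vanishes outside $S_j$. Its $L^2$ norm on $M\times[0,T]$ is as small as we wish, given $g^j$. By Lemma~\ref{stability}(c),
\[
\iint|\nabla(g^{j+1}-g^j)|^2\le C|S_j|+2^{-j}.
\]
The square roots are summable, so $\nabla g\in L^2$.
\end{proof}

\begin{remark}
On a closed manifold, $g$ is bounded, has finite energy, and is continuous in time with values in $L^2$. So it solves \eqref{rdt}, written in divergence form, in the sense of distributions with initial value $\gamma$.
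\end{remark}

\section{Existence and continuation through singularities}\label{s:exist}

\begin{theorem}\label{existence}
Every connected Riemannian manifold $(M,g_0)$ of dimension $n\ge3$ is the initial slice of a weak Ricci flow on $[0,\infty)$. At every positive time the metric is complete and has bounded curvature.
\end{theorem}

\begin{proof}
By a theorem of M\"uller and Nardmann \cite{MN}, there is a smooth $\chi\ge0$ such that $\gamma'=e^{2\chi}g_0$ is complete, has positive injectivity radius, and has bounded curvature with all derivatives. Take $h=\gamma'$. The solution of \eqref{rdt} from $\gamma'$ exists for a short time. After adding a large constant to $\chi$, parabolic scaling shows that it exists on $[0,1]$. Theorem~\ref{expand}(II) gives a piece on $[0,1]$ with initial metric $g_0$.

Its final metric is tame. So we can repeat the argument on $[1,2]$ with a large constant $\chi$ and a new reference, and so on.
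\end{proof}

Now let $g_t$ be a smooth Ricci flow on a closed manifold, with first singular time $T<\infty$. Let $\Omega$ be the set of points having a neighborhood on which the curvature stays bounded as $t\uparrow T$. By the local estimates of \cite{Shi}, $g_t$ converges smoothly on $\Omega$ to a metric $g_T$.

\begin{corollary}\label{continuation}
If $n\ge3$ and $\Omega\ne\emptyset$, then the flow extends to a Ricci flow spacetime defined for all times. It agrees with $g_t$ on $[0,T)$, and its slice at time $T$ is $(\Omega,g_T)$ minus a closed null set. Brownian motion from every point almost surely reaches the initial slice, and \eqref{HN} holds.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{existence} to each component of $(\Omega,g_T)$, and attach the regular parts to $M\times[0,T)$. A heat solution on $M\times[s,T)$ with smooth initial value is bounded and has bounded gradient. By interior estimates it extends smoothly to $\Omega\times\{T\}$. So the proof of Proposition~\ref{path} continues across time $T$.
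\end{proof}

\section{The $h$-principle}\label{s:h}

In this section $M$ is closed and $n\ge3$. For a metric $G$, let $\cD(G)$ be the cone of symmetric tensors with $0\le D\le\frac12(\tr_GD)G$. Its elements of trace $2$ are those with $0\le D\le G$, and these form the convex hull of the rank two orthogonal projections. The cone is unchanged when $G$ is rescaled, and $G$ lies in its interior.

\begin{theorem}\label{hprinciple}
Let $G_t$, $t\in[0,T]$, be a smooth family of metrics, and let $D=\Ric(G)+\frac12\partial_tG$. The following are equivalent.
\begin{enumerate}
\item[(a)] $D\in\cD(G)$ at every point and time.
\item[(b)] There are weak Ricci flows $g^j$ relative to $G$, starting from $G_0$, such that
\[
\int_0^T\|(g^j)^{-1}-G^{-1}\|\,dt\to0 .
\]
\end{enumerate}
Moreover, suppose that $G$ is defined on $[0,\infty)$ and that $D$ is everywhere interior to $\cD(G)$. Then for each $\eta>0$ there is a weak Ricci flow $g$ on $[0,\infty)$, relative to $G$ and starting from $G_0$, with $\nabla g$ locally in $L^2$ and
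\[
\int_0^\infty\bigl(\|g-G\|+\|g^{-1}-G^{-1}\|\bigr)\,dt<\eta .
\]
\end{theorem}

\subsection{Construction of the approximating flows}
We first combine the expansions of Theorem~\ref{expand}.

\begin{lemma}\label{paths}
Let $\gamma_s$, $s\in[0,1]$, be a smooth path of metrics with $\partial_s\gamma_s$ interior to $\cD(\gamma_s)$. Given a reference, a time $t_0$ and $\eta>0$, there is a finite-energy weak flow from $\gamma_0$ on an interval $[t_0,t_1]$, with $t_1\le t_0+\eta$, such that
\[
\|g_{t_1}-\gamma_1\|\le\eta,\qquad\int_{t_0}^{t_1}\bigl(\|g\|+\|g^{-1}\|\bigr)\,dt\le\eta .
\]
\end{lemma}

\begin{proof}
The tensors whose vector of eigenvalues is spread form an open cone. Its closure contains the rank two projections, since $(1,1,e,\dots,e)$ is spread for small $e>0$. Its convex hull is open and convex, and so it contains the interior of $\cD$.

Each interior tensor is thus a positive combination of finitely many tensors with spread eigenvalues. By openness we may assume that these span all symmetric tensors. Nearby tensors are then positive combinations of the same ones, with smooth coefficients. A partition of unity on $M\times[0,1]$ gives a finite sum
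\[
\partial_s\gamma_s=2\sum_m\chi_m\sum_i\omega_{m,i}\,\theta_m^i\otimes\theta_m^i .
\]
Here each $\omega_m$ is spread, $\theta_m(s)$ is a $\gamma_s$-orthonormal coframe on an open set, and $\chi_m(\cdot,s)\ge0$ has compact support in that set.

Divide $[0,1]$ into steps of length $\tau$. At the step beginning at $s$, treat the indices $m$ in turn. For each, orthonormalize $\theta_m(s)$ for the current metric $\gamma$, and apply Theorem~\ref{expand}(I) with $\chi=\tau\chi_m(\cdot,s)$ and $\omega=\omega_m$. Stop the resulting piece at the time $\vartheta$. If the accuracy is high enough, this changes $\gamma$ by
\[
2\tau\chi_m\sum_i\omega_{m,i}\,\theta_m^i\otimes\theta_m^i+O\bigl(\tau^2+\tau\|\gamma-\gamma_s\|\bigr).
\]
The error $e_k$ after $k$ steps therefore satisfies $e_{k+1}\le(1+C\tau)e_k+C\tau^2$, so $e_k=O(\tau)$. Only finitely many pieces are used, and each can be given arbitrarily small duration and integral.
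\end{proof}

\begin{proof}[Proof of the last assertion of Theorem~\ref{hprinciple}, and of (a)$\Rightarrow$(b)]
Suppose first that $D$ is interior, and take $h=G$. Choose times $0=t_0<t_1<\cdots$ tending to infinity, with steps $\tau_k=t_{k+1}-t_k$ that are small in terms of $\eta$ and of $G$ near $t_k$. Assume that the flow has been built up to a time $t_k'\in[t_k,t_k+\tau_k^2]$, where it is within $\tau_k^2$ of $G_{t_k}$.

The DeTurck field of $G$ vanishes. So on $[t_k,t_{k+1}]$ the family $\hat g_t=G_t-2(t-t_k)D_{t_k}$ solves \eqref{rdt} up to an error $O(\tau_k)$. By Lemma~\ref{stability}(a), the smooth solution continues to time $t_{k+1}$ and stays within $O(\tau_k^2)$ of $\hat g$. In particular it stays within $O(\tau_k)$ of $G$.

The straight segment from $g_{t_{k+1}}$ to $G_{t_{k+1}}$ has velocity $2\tau_k(D_{t_k}+O(\tau_k))$, which is interior to the cone along the segment. Lemma~\ref{paths} brings us within $\tau_{k+1}^2$ of $G_{t_{k+1}}$, in time at most $\tau_{k+1}^2$. It does so with an arbitrarily small contribution to the integral in the theorem. This completes the induction. The errors do not accumulate, because each step aims at $G$ afresh. The same construction works on $[0,T]$.

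If only (a) holds, replace $G$ by $cG$, where $c(t)=1+e\,(e^{Kt}-1)$ and $e>0$. This does not change the connection, and it changes $D$ to
\[
cD+e\bigl(\tfrac12Ke^{Kt}G-(e^{Kt}-1)\Ric(G)\bigr).
\]
This is interior if $K$ is large. Letting $e\to0$ gives (b).
\end{proof}

\subsection{The constraint on limits}

\begin{proof}[Proof of (b)$\Rightarrow$(a)]
Passing to a double cover, we may assume that $M$ is oriented. Put $e_j(t)=\|(g_t^j)^{-1}-G_t^{-1}\|$. Along a subsequence, both $e_j(t)$ and $\int_0^t(t-r)^{-1/2}e_j(r)\,dr$ tend to zero for almost every $t$, since both tend to zero in $L^1$. Let $s<t$ be two such times.

Let $P^j$ and $P$ be the heat evolutions of $g^j$ and $G$. For smooth $f$, let $u_r=P_{r,s}f$. The heat operator of $g^j$ applied to $u$ is $O(e_j)$. By \eqref{duhamel} and \eqref{grad}, $P_{t,s}^jf\to u_t$ in $C^1$. By density, $P^j_{t,s}f\to P_{t,s}f$ uniformly for all continuous $f$.

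Let $\Psi$ be a convex function on $n\times n$ matrices that is invariant under right multiplication by $SO(n)$. For $f\colon M\to\R^n$ and a metric $g$, write $\Psi_g(Df)=\Psi(Df\circ U)$, where $U$ is any positive orthonormal frame. The horizontal lift is continuous, so it preserves orientation. Proposition~\ref{path} and Jensen's inequality give
\[
\Psi_{g_t^j}(DP^j_{t,s}f)\le P^j_{t,s}\bigl[\Psi_{g_s^j}(Df)\bigr].
\]
Letting $j\to\infty$, we obtain
\begin{equation}\label{jensen}
\Psi_{G_t}(DP_{t,s}f)\le P_{t,s}\bigl[\Psi_{G_s}(Df)\bigr].
\end{equation}
By continuity this holds for all $s<t$.

Fix $p\in M$, $s<T$, a positive orthonormal frame at $p$, and a matrix $\sigma$ near which $\Psi$ is smooth. Choose $f$ with $Df=\sigma$ and $\Hess f=0$ at $p$. In a frame kept orthonormal by $\partial_te=-\frac12(\partial_tG)e$, Bochner's formula reads $(\partial_t-\Delta)Du=-Du\circ D$. Differentiating \eqref{jensen} at $t=s$ therefore gives
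\begin{equation}\label{deriv}
\frac{d}{dr}\Big|_{r=0}\Psi(\sigma+r\sigma D)\ge0 .
\end{equation}
Taking $\Psi$ to be the squared length of the first row, and $\sigma=I$, we get $D_{11}\ge0$.

Next, let $J=\diag(-1,1,\dots,1)$ and $\Psi(\sigma)=\max_{O\in SO(n)}\tr(J\sigma O)$. When $\det\sigma>0$, this is the sum of the singular values minus twice the smallest. It is smooth near $\sigma=\diag(\lambda,1,\dots,1)$ for $0<\lambda<1$, and there the maximum is attained at $O=I$. So \eqref{deriv} reads
\[
0\le\tr(J\sigma D)=\tr D-(1+\lambda)D_{11}.
\]
Letting $\lambda\uparrow1$ gives $D_{11}\le\frac12\tr D$. The frame was arbitrary, so (a) follows.
\end{proof}

For example, a static metric of nonnegative sectional curvature satisfies (a), and so it is a limit of weak Ricci flows. On a flat torus, the supersolution that stretches a single direction violates (a) and is not such a limit.

\begin{corollary}\label{anypath}
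Let $\gamma_t$, $t\ge0$, be any smooth path of metrics on a closed manifold of dimension $n\ge3$. There is a smooth function $c(t)\ge1$, with $c(0)=1$, such that for every $\eta>0$ some weak Ricci flow from $\gamma_0$ satisfies
\[
\int_0^\infty\bigl\|c(t)^{-1}g_t-\gamma_t\bigr\|_{\gamma_t}\,dt<\eta .
\]
\end{corollary}

\begin{proof}
For $G=c\gamma$ we have $2D=c'\gamma+c\,\partial_t\gamma+2\Ric(\gamma)$. This is interior to $\cD(G)$ if $c'/c$ is large enough at each time. Apply the last assertion of Theorem~\ref{hprinciple}.
\end{proof}

\end{document}
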